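# Diameters of Random Hyperbolic Surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the diameter of a Weil–Petersson random hyperbolic surface of genus $g$ is $\log g+\log\log g+O(1)$ in probability. In particular, a typical surface has, to first order, the smallest diameter that its area permits. The best earlier upper bound known to us is $(2+o(1))\log g$. The proof grows balls around two points until their areas exceed $\sqrt g$, and then joins the balls by regluing the surface along long simple geodesics.

## 1. Introduction

A closed hyperbolic surface of genus $g\ge2$ is a compact oriented quotient $X=\Gamma\backslash\mathbb H$ of the hyperbolic plane. Its area is $V=4\pi(g-1)$. The moduli space $\mathcal M_g$ of such surfaces has finite Weil–Petersson volume, and normalizing this volume gives a probability measure $\mathbb P$. See [14] for background.

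A ball of radius $r$ in $\mathbb H$ has area $2\pi(\cosh r-1)$, and balls in $X$ are no larger. Hence $\operatorname{diam}X\ge\log g$, and at most a fraction $e^{-s}$ of all pairs of points lie within distance $\log g-s$. Three questions arise.

- (A) Does a typical surface attain the bound $\log g$ asymptotically?
- (B) If so, what is the next term?
- (C) How rare are the pairs of points at distance well above $\log g$?

Much is known for models assembled from a random pairing. Bollobás and Fernandez de la Vega [2] showed that a random $d$-regular graph on $n$ vertices has diameter $\log_{d-1}(n\log n)+O(1)$. Budzinski, Curien and Petri showed that suitable random gluings of pairs of pants have diameter $(1+o(1))\log g$ [3], whereas random Belyi surfaces have diameter $(2+o(1))\log g$ [4].

For the Weil–Petersson model, Mirzakhani [14] proved the upper bound $40\log g$. Later improvements came from the spectral gap, through an observation of Magee. The gap of Wu and Xue [18] and Lipnowski and Wright [9] gives $(4+o(1))\log g$. The optimal gap of Anantharaman and Monk [1] gives $(2+o(1))\log g$. An optimal gap also places *most* pairs at distance $(1+o(1))\log g$ [5], but the diameter is decided by the exceptional pairs.

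We answer (A) and (B), and give a doubly exponential bound for (C). The method is adapted from the work of Lalley and Su [8] on the contact process on a random regular graph. They grow the process on the covering tree from each of two vertices, until the two infected sets are large enough to meet. Each set has many *pioneer points*, which border unexplored branches, and the part of the random pairing not yet revealed joins the two sides there. For graph distance, two-sided growth goes back to [2].

A Weil–Petersson surface has no unrevealed pairing. We supply a substitute by cutting along a simple closed geodesic that touches the two balls at antipodal points, and regluing with a half twist. We then count these operations in both directions, as in the switching method of McKay and Wormald [12].

**Theorem 1.1.** *Fix $\varepsilon>0$. There are constants $c,C>0$ and, for all large $g$, sets $\mathcal A_g\subset\mathcal M_g$ with $\mathbb P(\mathcal A_g)\ge1-\varepsilon$, such that the following holds. If $x,y$ are independent uniform points of $X$ and $0\le s\le2\log\log g$, then*
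$$\mathbb P\{X\in\mathcal A_g,\ d(x,y)>\log g+s\}\le C\exp(-ce^{s}).$$

**Theorem 1.2.** *For every $\varepsilon>0$ there is a constant $C$ such that, for all large $g$,*
$$\mathbb P\{\,|\operatorname{diam}X-\log g-\log\log g|\le C\,\}\ge1-\varepsilon .$$

Theorem 1.1 is proved in Section 4 and Theorem 1.2 in Section 5. From now on $\varepsilon$ is fixed, $g$ is large, and the positive constants $c,C,C_1,\dots$ depend only on $\varepsilon$.

## 2. Preliminaries: Geodesics on a Typical Surface

Identify $T^1\mathbb H$, with its Sasaki metric, with $G=\mathrm{PSL}_2(\mathbb R)$. Then $T^1X=\Gamma\backslash G$, and the geodesic flow is $v\mapsto va_t$. Write $\bar v$ for the base point of $v$, and $T^1A$ for the set of vectors based in $A$. Liouville measure is normalized so that $|T^1A|$ equals the area $|A|$. The *displacement* of $b\in G$ is the distance in $\mathbb H$ between $\bar v$ and $\overline{vb}$, which does not depend on $v$.

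An *arc* is a geodesic segment, possibly crossing itself. It is determined by its initial vector $v$ and its length $t$, and polar coordinates give
$$\iint\sum_{\alpha:\,x\to y}F(\alpha)\,dx\,dy=2\pi\int_0^\infty\!\!\int_{T^1X}F(v,t)\,dv\,\sinh t\,dt. \tag{2.1}$$

Given $\sigma\in(0,1)$, call $X$ *typical* if it has the following properties.

- (T1) Every closed geodesic has length at least $\sigma$.
- (T2) The first positive Laplace eigenvalue satisfies $\lambda_1(X)\ge\frac14-(\log g)^{-2}$.
- (T3) For each $z\in\mathbb H$, the elements $h\in\Gamma$ with $d(z,hz)\le\frac1{10}\log g$ lie in one cyclic subgroup.
- (T4) For each $D\le20\log g$, at most $e^D\log^2g$ primitive closed geodesics have length at most $D$.

**Proposition 2.1.** *If $\sigma=\sigma(\varepsilon)$ is small, the set $\mathcal A_g$ of typical surfaces has probability at least $1-\varepsilon$.*

*Proof.* We quote four results.

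1. Mirzakhani [14] shows that (T1) fails with probability $O(\sigma^2)$.
2. Hide, Macera and Thomas [6] show that $\lambda_1\ge\frac14-O(g^{-c})$ with probability tending to one, for an absolute $c>0$.
3. Monk and Thomas [15] show that for each $\kappa<1$, with probability tending to one, $X$ is $\kappa\log g$-tangle-free. They also show that on such a surface the elements moving a given point less than $\frac\kappa2\log g$ lie in a cyclic group.
4. Lipnowski and Wright [9] show that for any fixed $D_0$, after discarding a set of arbitrarily small probability, the expected number of primitive closed geodesics of length at most $D$ is $O(e^D)$, uniformly in $D\le D_0\log g$.

The first three give (T1)–(T3). The fourth gives (T4), by Markov's inequality at the $O(\log g)$ integer values of $D$. ∎

We also use Ratner's mixing theorem [16], with the uniform constants of [11]. If $Y\in\mathcal M_g$ and $\lambda_1(Y)\ge1/5$, then
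$$\Big|\int_{T^1Y} f_1(v)f_2(va_t)\,dv-\frac1V\int f_1\int f_2\Big|\le Ce^{-|t|/5}\|f_1\|_*\|f_2\|_* . \tag{2.2}$$
Here $C$ is absolute and $\|f\|_*=\|f\|_2+\|\partial_\theta^3f\|_2$, where $\partial_\theta$ differentiates along the circle fibres. For functions of the base point alone, this is the $L^2$ norm.

**Proposition 2.2.** *Suppose that $\lambda_1(Y)\ge1/5$ and that $p,q\in Y$ have injectivity radius at least $1$. If $t\ge5\log g$, then at most $Ce^t/g$ arcs from $p$ to $q$ have length at most $t$.*

*Proof.* If there are $N$ such arcs, then any two points of $B(p,1)$ and $B(q,1)$ are joined by at least $N$ arcs of length at most $t+2$. By (2.1) and (2.2),
$$N\le C\int_0^{t+2}(g^{-1}+e^{-u/5})\sinh u\,du\le Ce^t/g. \qquad∎$$

Next we show that every ball grows as in $\mathbb H$, up to a constant factor. Only here is the full strength of (T2) needed.

**Proposition 2.3.** *If $X$ is typical, then $|B(x,R)|\ge ce^R$ for all $x\in X$ and $26\le R\le\log g$.*

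*Proof.* Let $W_t=\sin\big(t\sqrt{\Delta-1/4}\big)\big/\sqrt{\Delta-1/4}$, with $\Delta\ge0$. On $\mathbb H$ this wave operator has the classical kernel
$$(2\sqrt2\,\pi)^{-1}(\cosh t-\cosh d)_+^{-1/2}.$$
Let $f$ be the indicator of the embedded ball $B(x,\sigma/2)$, and let $\tilde f$ be the indicator of the same ball around one lift $\tilde x$.

For $t\ge1$ we have $\cosh t-\cosh d\ge ce^t\min(t-d,1)$. The singularity is integrable, so $0\le W_t\tilde f\le Ce^{-t/2}$, with support in $B(\tilde x,t+1)$. Two balls of radius $t+1$ in $\mathbb H$ with centres $d$ apart overlap in area at most $Ce^{t-d/2}$. Unfolding therefore gives
$$\|W_tf\|_2^2\le C\sum_{h:\,d(\tilde x,h\tilde x)\le2t+2}e^{-d(\tilde x,h\tilde x)/2}.$$
Take $t=(R-1)/25$. By (T3) and (T1), the sum is at most $\sum_{j\in\mathbb Z}e^{-|j|\sigma/2}\le C$.

Now compare $W_{25t}$ with $W_t$ on each eigenspace. For real $\nu$ we have $|\sin25t\nu|\le25|\sin t\nu|$. For $0\le\nu\le1/\log g$ we have $\sinh25t\nu\le C\sinh t\nu$. By (T2), these cases cover every positive eigenvalue. Constants are multiplied by $2\sinh(25t/2)$. Hence
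$$\|W_{25t}f\|_2^2\le C\|W_tf\|_2^2+Ce^R/g\le C,\qquad \int W_{25t}f\ge ce^{R/2}.$$
Since $W_{25t}f$ is supported in $B(x,R)$, the Cauchy–Schwarz inequality finishes the proof. ∎

The last estimate says that the ends of an arc are seldom joined by a second short arc.

**Proposition 2.4.** *Let $X$ be typical, let $b\in G$ have displacement $t$, and let $\rho\ge0$ satisfy $t+\rho\le20\log g$. The set of $v\in T^1X$ whose lifts satisfy $d(h\bar v,\overline{vb})\le\rho$ for some $h\in\Gamma\setminus\{1\}$ has measure at most $Ce^\rho\log^4g$.*

*Proof.* Fix the lifted base point $z$ and an element $h\ne1$, and put $d=d(z,hz)\ge\sigma$. The point $\overline{vb}$ is uniform on the circle of radius $t$ about $z$. It can be within $\rho$ of $hz$ only if $d\le D:=t+\rho$. In that case the law of cosines bounds the angle $\vartheta$ at $z$ by
$$\sinh t\,\sinh d\,(1-\cos\vartheta)\le\cosh\rho .$$
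This allows a fraction at most $Ce^{(\rho-t-d)/2}$ of the circle, a bound which is trivial if $t\le1$. It is thus enough to prove
$$\int_X\sum_{h\ne1:\ d(z,hz)\le D}e^{-d(z,hz)/2}\,dz\le Ce^{D/2}\log^4g. \tag{2.3}$$

Unfold by conjugacy classes. The $j$th power of a primitive geodesic of length $\ell$ gives an integral over a cylinder. At distance $u$ from its core,
$$\sinh(d/2)=\cosh u\,\sinh(j\ell/2),$$
and the area element is $\ell\cosh u\,du$. The constraint $d\le D$ forces $u\le C\log g$. The contribution is therefore at most $C\ell\log g/\sinh(j\ell/2)$.

By (T1), the sum over $j\ge1$ is at most $Ce^{-\ell/2}\log^2g$. Summing over primitive geodesics with $\ell\le D$ and using (T4) gives (2.3). ∎

## 3. Regluing a Random Hyperbolic Surface

Throughout the rest of the paper,
$$w=\tfrac1{50}\log g,\qquad T=6\log g,\qquad L=6T.$$

### 3.1 Half twists

A *multicurve* $\boldsymbol\gamma$ is a finite set of disjoint simple closed geodesics. Let $X^{\boldsymbol\gamma}$ be the surface obtained by cutting along each component and regluing after a shift by half its length. Points off $\boldsymbol\gamma$ belong to both surfaces, and repeating the operation returns $X$.

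Given a measurable, isometry-invariant set $\mathcal S$ of quadruples $(X,x,y,\boldsymbol\gamma)$, define
$$\operatorname{out}(X,x,y)=\#\{\boldsymbol\gamma:(X,x,y,\boldsymbol\gamma)\in\mathcal S\},\qquad
\operatorname{in}(Y,x,y)=\#\{\boldsymbol\gamma:(Y^{\boldsymbol\gamma},x,y,\boldsymbol\gamma)\in\mathcal S\}.$$

**Proposition 3.1.** $\displaystyle\mathbb E\iint\operatorname{out}(X,x,y)\,dx\,dy=\mathbb E\iint\operatorname{in}(X,x,y)\,dx\,dy.$

*Proof.* Treat each topological type of multicurve separately. As in [13], the sum over that type unfolds to an integral over Teichmüller space modulo the stabilizer of $\boldsymbol\gamma$.

Extend $\boldsymbol\gamma$ to a pants decomposition. By Wolpert's formula [17], the volume is $\prod d\ell_i\,d\tau_i$ in Fenchel–Nielsen coordinates. The half twist is the map $\tau_i\mapsto\tau_i+\ell_i/2$ on the components of $\boldsymbol\gamma$. It preserves this volume and commutes with the stabilizer. It also preserves $dx\,dy$. ∎

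Call a finite family of primitive closed geodesics *wide* if all their lifts to $\mathbb H$ are more than $2w$ apart. A wide family is a multicurve with disjoint embedded collars of width $w$ on each side. It remains wide after the half twist.

**Proposition 3.2.** *If $X$ is typical and $\boldsymbol\gamma$ is wide, then $\lambda_1(X^{\boldsymbol\gamma})\ge1/5$.*

*Proof.* Choose functions $\chi_1,\chi_2$ of the distance to $\boldsymbol\gamma$, with $\chi_1^2+\chi_2^2=1$ and gradients $O(1/w)$, such that $\chi_1$ vanishes near $\boldsymbol\gamma$ and $\chi_2$ is supported in the collars. For $f$ on $X^{\boldsymbol\gamma}$, the usual localization formula gives
$$\|\nabla f\|_2^2\ge\|\nabla(\chi_1f)\|_2^2+\|\nabla(\chi_2f)\|_2^2-Cw^{-2}\|f\|_2^2 .$$
The function $\chi_2f$ is compactly supported in hyperbolic cylinders, whose spectrum starts at $1/4$. The function $\chi_1f$ can be regarded as a function on $X$. So by (T2), on the codimension-one subspace $\int\chi_1f=0$ we have $\|\nabla f\|_2^2\ge(\frac14-o(1))\|f\|_2^2$. The min–max principle gives the claim. ∎

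Our curves will have length in $[L-1,L+1]$. Their points then have injectivity radius at least $1$ in $X^{\boldsymbol\gamma}$, so Proposition 2.2 applies to them.

### 3.2 A construction of random closed geodesics

We produce closed geodesics through prescribed places by combining mixing with the closing lemma, a device familiar from Margulis [10] and Kahn and Markovic [7]. Fix a typical $X$, and write $\mathbf P$ for probabilities with $X$ fixed.

Let $U$ be a small symmetric neighbourhood of the identity in $G$, and let $\phi$ be a smooth symmetric probability density supported in $U$. Both depend only on $\varepsilon$. By (T1), we may assume that $u\mapsto vu$ is injective on $U$ for every $v\in T^1X$.

A *step* takes $v$ to $vua_Tu'$, where $u,u'$ are independent with density $\phi$. Put $\phi_v(vu)=\phi(u)$. By (2.2), the transition density satisfies, uniformly in $v$ and $v'$,
$$K(v,v')=\int\phi_v(\omega)\phi_{v'}(\omega a_T)\,d\omega=\frac{1+o(1)}V .$$
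The corresponding density $\tilde K$ on $G$ is at most $Ce^{-T}$. Indeed, only a fraction $O(e^{-T})$ of the directions at a point of $\mathbb H$ lead at time $T$ into a given unit ball.

Let $A,B\subset X$ have positive area. Let $\mathcal P\subset T^1A$ and $\mathcal Q\subset T^1B$ satisfy $|\mathcal P|\ge c|A|$ and $|\mathcal Q|\ge c|B|$. The construction has three stages.

1. Choose independent vectors $v_0,\dots,v_5$, with $v_0$ uniform in $\mathcal P$, $v_3$ uniform in $\mathcal Q$, and the others uniform in $T^1X$. Put $v_6=v_0$.
2. Independently for each $i$, join $v_i$ to $v_{i+1}$ by a step conditioned on its endpoints. Set $\xi(iT+t)=v_iu_ia_t$ for $0\le t<T$, and extend $\xi$ with period $L$.
3. Let $\gamma$ be the closed geodesic that shadows $\xi$.

The last stage uses the Anosov closing lemma in $G$, whose constants do not depend on $X$. If $U$ is small, the length of $\gamma$ is within $1/100$ of $L$. Moreover, after lifting, $\dot\gamma(t)$ is within $1/100$ of $\xi(t)$ for $|t|\le L$, and $\dot\gamma(iT)$ is within $1/100$ of $v_i$.

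Steps with no common endpoint are independent. Since $VK\to1$, the law of $\xi$ on $(-2T,2T)$ given $v_0$ is at most twice the law of the *free path* $t\mapsto v_0b_t$, whose steps are unconditioned. Here $(b_t)$ is independent of $v_0$, and $b_t$ has displacement within $1$ of $|t|$. The same holds around time $3T$, with $v_3$ in place of $v_0$.

**Proposition 3.3.** *Put $a=\min(|A|,|B|)$.*

*(a) For $E\subset X$ and $|t|<2T$,*
$$\mathbf P\{\bar\xi(t)\in E\}\le C\Big(|E|/g+e^{-|t|/5}\sqrt{|E|/|A|}\Big).$$
*The same holds for $\xi(3T+t)$, with $B$ in place of $A$.*

*(b) The probability that $\gamma$ is not wide is at most $g^{1/20}/a$. So is the probability that $\gamma$ comes within $2w$ of a given closed geodesic of length at most $L+1$.*

*(c) If a primitive closed geodesic $\gamma_0$ spends length $\tau$ within distance $1$ of $A$, then*
$$\mathbf P\{\gamma=\gamma_0\}\le \frac{C\tau g^2e^{-L}}{|A||B|}.$$

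*Proof.* (a) Pass to the free path and condition on $b_t$. The density of $v_0$ is at most $C1_{T^1A}/|A|$. Write $b_t$ as a rotation, followed by the flow for its displacement, followed by a rotation. Now apply (2.2) to $1_A$ and $1_E$.

(b) Right multiplication preserves Liouville measure. So along the free path, conditionally on $(b_t)$, each $\xi(t)$ has density at most $C/a$. The $(2w+1)$-neighbourhood of the given geodesic has area at most $CLe^{2w}$. Summing over integer times gives the second assertion.

Suppose that $\gamma$ is not wide, which includes the case that it is not primitive. Then there are integer times $t,t'$ with $|t-t'|\le3T+2$, and an element $h\ne1$, such that $h$ moves the lift of $\bar\xi(t)$ to within $2w+3$ of the lift of $\bar\xi(t')$.

If $t,t'$ lie in equal or adjacent steps, pass to the free path and apply Proposition 2.4 with $b=b_t^{-1}b_{t'}$. The probability is at most $Ce^{2w}\log^4g/a$. Otherwise the two points are independent, and the probability is at most $Ce^{2w}/a$. Up to periodicity there are $O(\log^2g)$ pairs of times, and $e^{2w}=g^{1/25}$.

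(c) Let $h\in\Gamma$ represent one of the two orientations of $\gamma_0$. Lift the $v_i$ along the path, with $\tilde v_6=h\tilde v_0$. The probability of obtaining the class of $h$ is
$$\int_{\langle h\rangle\backslash G}\int_{G^5}\frac{1_{\mathcal P}(v_0)1_{\mathcal Q}(v_3)}{|\mathcal P||\mathcal Q|V^4}\prod_{i=0}^5\frac{\tilde K(\tilde v_i,\tilde v_{i+1})}{K(v_i,v_{i+1})}\,d\tilde v_5\cdots d\tilde v_0 .$$
The integrand is at most $Cg^2e^{-L}/(|A||B|)$. By shadowing, it vanishes unless $\tilde v_0$ lies in a set of volume $C\tau$ along the axis of $h$. Given $\tilde v_0$, each other $\tilde v_i$ is confined to a set of bounded volume. ∎

## 4. A Switching Argument

### 4.1 Heuristics and strategy

In this section we prove Theorem 1.1. Define $R$ by $2R+2=\log g+s$, and call $(x,y)$ *far* if $d(x,y)>2R+2$.

The reason for the theorem is as follows. The balls of radius $R$ about $x$ and $y$ have areas whose product is of order $ge^s$. So about $e^{L+s}/g$ closed geodesics of length near $L$ touch the two balls at antipodal points, and a half twist along one of them can make the balls meet. To undo a given meeting we need a geodesic through a given place, and there are only about $e^L/g$ of those. Meetings are thus easier to create than to remove, by a factor $e^s$. We create $k$ of them at once.

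To make this precise, fix $1\le k\le\log^2g$. For a surface $Y$ put
$$M(Y,x,y)=\{z\in Y: d_Y(x,z)\le R+1,\ d_Y(y,z)\le R+1\}.$$
Let $\mathcal S$ consist of the quadruples with the following properties, where $Y=X^{\boldsymbol\gamma}$ and $C_2$ is fixed in Section 4.2.

1. $X$ is typical and $(x,y)$ is far in $X$.
2. $\boldsymbol\gamma$ is wide and has $k$ components, with lengths in $[L-1,L+1]$.
3. Every component of $\boldsymbol\gamma$ meets $M(Y,x,y)$.
4. $M(Y,x,y)$ is covered by $C_2k$ balls of radius $C_2$ centred on $\boldsymbol\gamma$.

We will show that every far pair on a typical surface satisfies
$$\operatorname{out}(X,x,y)\ge\frac1{2\,k!}\big(ce^{L+s}/g\big)^k, \tag{F}$$
and that every triple $(Y,x,y)$ satisfies
$$\operatorname{in}(Y,x,y)\le\frac1{k!}\big(Cke^{L}/g\big)^k. \tag{B}$$

*Proof of Theorem 1.1, given (F) and (B).* Proposition 3.1 yields
$$\mathbb P\{X\in\mathcal A_g,\ (x,y)\text{ is far}\}\le2(C_3ke^{-s})^k$$
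for some $C_3\ge1$. Take $k=\lfloor e^{s-1}/C_3\rfloor$, which is at most $\log^2 g$. The probability is then at most $2e^{-k}$, and this bound is trivial if $k=0$. ∎

### 4.2 The forward count

*Proof of (F).* Take $A=B(x,R)$ and $B=B(y,R)$. Both have area at least $ce^R\ge c\sqrt g$, by Proposition 2.3.

Almost every point has a unique minimizing arc to $x$. Let $\mathcal P$ consist of the $v\in T^1A$ for which this arc leaves $\bar v$ to the left of $v$, at an angle in $[\pi/3,2\pi/3]$. Define $\mathcal Q\subset T^1B$ in the same way, using $y$ and the right side. Then $|\mathcal P|=|A|/6$ and $|\mathcal Q|=|B|/6$. These vectors play the role of the pioneer points of [8].

Sample $\gamma$ as in Section 3.2. Call it *admissible* if it is wide and if, for both $z=x$ and $z=y$,
$$d(z,\gamma)\ge R-C_1,\qquad \operatorname{length}\big(\gamma\cap B(z,R+2)\big)\le C_1 . \tag{4.1}$$
For fixed $u$, Proposition 3.3(a) shows that the expected time per period that $\bar\xi$ spends in $B(z,R+u)$ is at most $Ce^{u/2}+o(1)$. If the first inequality in (4.1) fails, this time is at least $1$ for $u=2-C_1$. If the second fails, it is at least $C_1-1$ for $u=3$. By Markov's inequality and Proposition 3.3(b), we can fix $C_1$ so that $\gamma$ is admissible with probability at least $1/2$.

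Take $k$ independent samples, each conditioned to be admissible. By Proposition 3.3(b), they form a wide multicurve $\boldsymbol\gamma$ with probability at least $1/2$. We check properties 3 and 4 on this event.

*Property 3.* Consider one component $\gamma$, of length $\ell$. After its length is changed by at most $1/10$, the minimizing arc from $x$ to $\bar v_0$ ends on the left side of $\gamma$, at a parameter within $1/10$ of $0$.

This arc does not meet $\boldsymbol\gamma$ earlier. By (4.1), an earlier meeting would occur within $C_1+1$ of its end, and two distinct lifts would be less than $2w$ apart. The arc therefore survives in $Y$.

Likewise, an arc from $y$ of length at most $R+1/10$ survives in $Y$. It ends on the right side of $\gamma$, at a parameter within $1/5$ of $\ell/2$. The half twist brings the two endpoints within $1/2$ of each other, so both lie in $M(Y,x,y)$.

*Property 4.* Let $z\in M(Y,x,y)$, and join $x$ and $y$ to $z$ by minimizing arcs in $Y$. Since $(x,y)$ is far in $X$, one of these arcs meets $\boldsymbol\gamma$, say the one from $x$.

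Viewed in $X$, its first meeting point lies on $\boldsymbol\gamma$ within distance $R+1$ of $x$. By (4.1), the set of such points is covered by $Ck$ unit intervals of $\boldsymbol\gamma$. Their two sides give $2Ck$ unit intervals in $Y$. Again by (4.1), the arc has used length at least $R-C_1$ when it first meets $\boldsymbol\gamma$. So $z$ is within $C_1+1$ of one of these intervals. This gives property 4 with a suitable $C_2$.

Finally, by Proposition 3.3(c) and (4.1), each admissible curve has conditional probability at most
$$Cg^2e^{-L-2R}\le Cge^{-L-s}.$$
A set of ordered $k$-tuples of probability at least $1/2$ therefore has at least $\frac12(ce^{L+s}/g)^k$ elements. Dividing by $k!$ gives (F). ∎

### 4.3 The backward count

*Proof of (B).* We may assume that $\operatorname{in}(Y,x,y)$ counts at least one multicurve. Then $\lambda_1(Y)\ge1/5$ by Proposition 3.2. Also, $M(Y,x,y)$ is covered by $C_2k$ balls of radius $C_2$ whose centres have injectivity radius at least $1$. Fix one such cover.

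A closed geodesic of length at most $L+1$ that meets one of these balls is freely homotopic to an arc from the centre to itself, of length at most $L+1+2C_2$. By Proposition 2.2, at most $Cke^L/g$ such geodesics meet $M(Y,x,y)$. By property 3, every multicurve counted by $\operatorname{in}(Y,x,y)$ is a $k$-element subset of this collection. ∎

## 5. Asymptotic Size of the Diameter

We prove that each of the two bounds in Theorem 1.2 fails on a subset of $\mathcal A_g$ of probability $o(1)$. Since $\varepsilon$ is arbitrary, this suffices.

### 5.1 The upper bound

Suppose that $X$ is typical and $\operatorname{diam}X>\log g+s+2$. By (T1), the unit balls around the ends of a diameter supply far pairs of total measure at least $c$. By Theorem 1.1, this event has probability at most $Cg^2\exp(-ce^s)$. The bound tends to zero when $s=\log\log g+C$ and $C$ is large.

### 5.2 The lower bound

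Define $r$ by $e^r=\kappa g\log g$, where $\kappa\in(0,1)$ is chosen at the end. The constants below do not depend on $\kappa$. A *connection* of $(x,y)$ is an arc from $x$ to $y$ of length at most $r$. We now use half twists to destroy all the connections of a pair.

For $1\le N\le\log^2g$, let $\mathcal S_N$ consist of the quadruples with the following properties, where $Y=X^{\boldsymbol\gamma}$.

1. $X$ is typical and $\operatorname{diam}X\le r$.
2. $\boldsymbol\gamma$ is wide and has $N$ components, with lengths in $[L-1,L+1]$.
3. In $Y$, each component has a point within $r/2+1$ of $x$ whose antipode on that component is within $r/2+1$ of $y$.
4. $d_Y(x,y)>r$.

Write $\operatorname{out}_N$ and $\operatorname{in}_N$ for the corresponding counts.

**Proposition 5.1.** *Let $X$ be typical with $\operatorname{diam}X\le r$. For at least half of all pairs $(x,y)$, the number $N$ of connections lies in $[1,\log^2g]$ and*
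$$\operatorname{out}_N(X,x,y)\ge\tfrac12\,(ce^L/g)^N .$$

*Proof.* Choose $x,y$ independently and uniformly. For each connection $\alpha$, let $v_\alpha$ be the left unit normal at its midpoint. Independently for different $\alpha$, sample $\gamma_\alpha$ as in Section 3.2 with
$$A=B(\bar v_\alpha,1),\qquad \mathcal P=v_\alpha U,\qquad B=X,\qquad \mathcal Q=T^1X.$$
Lift $\alpha$ to an arc from $\tilde x$ to $\tilde y$, and let $\tilde\gamma_\alpha$ be the corresponding lift of $\gamma_\alpha$. If $|\alpha|\ge1$, these lifts cross within $1/10$ of the midpoint, at an angle within $1/10$ of a right angle. We call this the *planted crossing*.

We claim that, with probability $1-o(1)$, all of the following hold.

- (i) $N\le\log^2g$, and every connection has length at least $0.99\log g$.
- (ii) Each $\gamma_\alpha$ is wide.
- (iii) For each $\alpha$, every lift of $x$ within $0.9\log g$ of $\tilde\gamma_\alpha$ is a translate of $\tilde x$ by the stabilizer of $\tilde\gamma_\alpha$. The same holds for $y$.
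- (iv) For $\alpha\ne\alpha'$, the part of $\gamma_{\alpha'}$ outside the parameter interval $|t|\le0.3\log g$ is more than $2w$ from $\gamma_\alpha$.

By (2.1), the mean number of connections is at most $\log g$, and the mean number shorter than $0.99\log g$ is $o(1)$. This gives (i).

Also by (2.1), the expected number of connections violating (ii) or (iii) is at most $\log g$ times the probability of a violation for one random arc $\alpha$. This arc has a uniform initial vector $v$ and an independent length. For it, $v_0$ is uniform in $T^1X$, so Proposition 3.3(b) with $A=B=X$ gives (ii).

Suppose that (iii) fails for $x$. Then for some integer $|t|\le3T+1$ and some $h\ne1$, the point $h\tilde x$ is within $\rho=0.9\log g+1$ of the lift of $\bar\xi(t)$. If $|t|<2T$, then along the free path $\xi(t)=vb$ with $b$ independent of $v$. Proposition 2.4 bounds the probability by $Cg^{-0.1}\log^4g$. For the other values of $t$, Proposition 3.3(a) with $B=X$ and $E=B(x,\rho)$ gives the bound $Cg^{-0.05}$. The argument for $y$ is the same, and summing over $t$ gives (iii).

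For (iv), condition on $x,y$ and $\gamma_\alpha$. The $(2w+1)$-neighbourhood $E$ of $\gamma_\alpha$ has area at most $Cg^{0.04}\log g$. At each relevant integer time, Proposition 3.3(a) bounds the probability that the path for $\alpha'$ lies in $E$ by $Cg^{-0.04}\log g$. On the event (i) there are only $O(\log^5g)$ choices of $\alpha,\alpha'$ and the time. The claim follows.

Now assume (i)–(iv). We show that $\boldsymbol\gamma=\{\gamma_\alpha\}$ has properties 2–4. First, by (i) and (iii),
$$d(x,\gamma_\alpha),\ d(y,\gamma_\alpha)\ \ge\ |\alpha|/2-1\ \ge\ 0.49\log g. \tag{5.1}$$
We also need the following fact.

$(*)$ *If a lift of a connection $\alpha'$ has both ends within $0.9\log g$ of $\tilde\gamma_\alpha$, then it is a translate of the chosen lift of $\alpha$ by the stabilizer of $\tilde\gamma_\alpha$.*

Indeed, by (iii) its ends are $h^i\tilde x$ and $h^j\tilde y$, where $h$ generates the stabilizer. The translation length of $h$ exceeds $2r$, so $i=j$.

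*Property 2.* Suppose that $\alpha'\ne\alpha$ and that $\gamma_{\alpha'}(t)$ is within $2w$ of $\gamma_\alpha$ for some $|t|\le0.3\log g$. Then a lift of $\alpha'$ has both ends within
$$r/2+1+0.3\log g+2w<0.9\log g$$
of $\tilde\gamma_\alpha$, contrary to $(*)$. Together with (ii) and (iv), this shows that $\boldsymbol\gamma$ is wide.

*Property 3.* If a lift of a connection meets $\tilde\gamma_\alpha$, then by (5.1) both its ends are within $r-0.49\log g$ of $\tilde\gamma_\alpha$. By $(*)$, the planted crossings are therefore the only meetings of connections with $\boldsymbol\gamma$. So the two halves of each $\alpha$ survive in $Y$, where they end at antipodal points of $\gamma_\alpha$.

*Property 4.* Suppose that an arc in $Y$ of length at most $r$ joins $x$ to $y$. It must cross $\boldsymbol\gamma$, since otherwise it would be an uncrossed connection in $X$. If it crosses at least twice, then by (5.1) its length is at least $0.98\log g+2w>r$.

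So it crosses once. Its two pieces, viewed in $X$, end at antipodal points of some $\gamma_\alpha$. By (5.1), both pieces are shorter than $0.9\log g$. By (iii), both therefore end within $2\log g$ of the planted crossing, measured along $\gamma_\alpha$. This is impossible, since antipodal points are about $18\log g$ apart along the curve.

For at least half of all pairs $(x,y)$, the conditional probability of (i)–(iv) is at least $1/2$. A wide curve spends length at most $4$ in any ball of radius $2$. By Proposition 3.3(c), each wide value of $\gamma_\alpha$ therefore has probability at most $Cge^{-L}$. Distinct successful samples give distinct multicurves, because each component crosses exactly one connection. The bound on $\operatorname{out}_N$ follows. ∎

**Proposition 5.2.** *For every $Y\in\mathcal M_g$ and $1\le N\le\log^2g$,*
$$\iint\operatorname{in}_N(Y,x,y)\,dx\,dy\le Cg\log^5g\cdot\frac{(Ce^{r+L}/g^2)^N}{N!}.$$

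*Proof.* We may assume that $Y=X^{\boldsymbol\gamma}$ for some quadruple in $\mathcal S_N$. Then $\lambda_1(Y)\ge1/5$.

We first bound the support of the integrand. By property 4, it contains only pairs with $d_Y(x,y)>r$. Since $\operatorname{diam}X\le r$, each such pair is joined in $X$ by an arc of length at most $r$ that meets this fixed $\boldsymbol\gamma$. The vectors whose orbits meet $\boldsymbol\gamma$ within time $r$ have Liouville measure at most $CrNL$. By (2.1), the support has measure at most
$$CrNLe^r\le Cg\log^5g.$$

Next fix $(x,y)$. In each of $B_Y(x,r/2+1)$ and $B_Y(y,r/2+1)$, choose a maximal $1$-separated set among the points of injectivity radius at least $1$. Each set has at most $Ce^{r/2}$ points.

A component as in properties 2 and 3 is freely homotopic to the union of two arcs of length at most $L/2+3$, both joining a point of the first set to a point of the second. By Proposition 2.2, there are at most $Ce^r(e^{L/2}/g)^2$ possible components. Every multicurve counted by $\operatorname{in}_N(Y,x,y)$ is an $N$-element subset of them. ∎

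*Proof of the lower bound in Theorem 1.2.* Apply Proposition 3.1 to each $\mathcal S_N$, divide by $\frac12(ce^L/g)^N$, and sum over $N$. Propositions 5.1 and 5.2 give
$$\frac{V^2}2\,\mathbb P\{X\in\mathcal A_g,\ \operatorname{diam}X\le r\}\le Cg\log^5g\sum_{N\ge1}\frac{(C_4e^r/g)^N}{N!}\le Cg^{1+C_4\kappa}\log^5g$$
for some $C_4\ge1$. Choose $\kappa=1/(2C_4)$. The probability then tends to zero, and $r=\log g+\log\log g-\log(2C_4)$. ∎
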